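\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\MUG}{MU^{((G))}}
\newcommand{\BPG}{BP^{((G))}\langle m\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the periodic classes detected by higher real $K$-theories}
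\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which $v_h$-periodic families in a finite complex of type $h$ are seen by higher real $K$-theories when both the height and the group may vary. Infinitely many members of a family are detected in this way if and only if a single higher real $K$-theory of height $h$ detects them all. We also show that, at every prime, the higher real $K$-theories together detect only finitely many elements of the image of $J$, and only finitely many members of each $v_h$-periodic family in the sphere when $p-1$ does not divide $h$. The same holds for the connective models of Hill--Hopkins--Ravenel. We bound the $v_h$-torsion in the odd $MU$-homology of these models, with type $h$ coefficients, independently of the group.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a Lubin--Tate theory at a prime $p$, and let $G$ be a finite subgroup of its extended stabilizer group. The \emph{higher real $K$-theory} $E^{hG}$ of Hopkins and Miller is valued above all for its Hurewicz image. At heights $1$ and $2$ one finds the localizations of $KO$ and $TMF$, which detect infinite $v_1$- and $v_2$-periodic families. Raising the height or enlarging the group brings further classes of \emph{low} chromatic filtration into view. The Hopf map $\sigma$ vanishes in $KO$ and in $TMF$ but not in $E_3^{hC_2}$ \cite{HS}. The Kervaire classes belong to height $2$, and yet the theorems on their nonexistence use height $p-1$ when $p\ge5$ \cite{Rav} and a $C_8$-spectrum of height $4$ when $p=2$ \cite{HHR}.

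At the prime $2$, the theories with $G$ cyclic have connective models $\BPG^G$ \cite{HHR,BHSZ}, whose Hurewicz maps factor through the tower
\[
\Sph\to\cdots\to (MU^{((C_8))})^{C_8}\to(MU^{((C_4))})^{C_4}\to MU_\R^{C_2}.
\]
One would like to know how much of the stable stems can be reached by going on in this way. For a finite $p$-local spectrum $V$, we say that a ring spectrum $R$ \emph{detects} $x\in\pi_*V$ if $x$ is nonzero in $\pi_*(R\otimes V)$. We call $x$ \emph{visible} if it is detected by some higher real $K$-theory, of any height and for any group, or, when $p=2$, by some stage of the tower. Every class detected by one of the $\BPG^G$, or by the spectrum $\Omega$ of \cite{HHR}, is visible.

Write $\Gamma_h$ for the formal group of height $h\geq1$ over $\overline{\F}_p$ and $E_h$ for its Lubin--Tate theory. Our main result is that the passage to greater heights gains only finitely many members of any periodic family.

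\begin{theorem}\label{thm:main}
Let $V$ be a finite complex of type $h\ge1$ with a $v_h$-self map $v$, and let $x\in\pi_*V$. Then $v^tx$ is visible for infinitely many $t$ if and only if $x$ is detected by $E_h^{hH}$ for some finite $p$-subgroup $H\subset\Aut(\Gamma_h)$.
\end{theorem}

The theory that detects $v^tx$ is allowed to depend on $t$. At $p=2$ the theorem says that $KO$ and $TMF$ are already optimal at heights $1$ and $2$, up to finitely many members of each family. At every prime it shows that a class which dies $K(h)$-locally has only finitely many visible $v$-multiples. For the sphere itself we prove the following.

\begin{theorem}\label{thm:sphere}
Let $p$ be any prime.
\begin{enumerate}
\item Only finitely many elements of the image of $J$ are visible.
\item Suppose that $p-1$ does not divide $h$, and let $(V,v)$ be as in Theorem \ref{thm:main}. There is an integer $t_0$ such that no composite
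\[
\Sph^{d+t|v|}\to\Sigma^{t|v|}V\xrightarrow{v^t}V\to\Sph^0
\]
with $t\ge t_0$ is visible. In particular only finitely many $\beta_t$ are visible for $p\ge5$, and only finitely many $\gamma_t$ for $p\ge7$.
\end{enumerate}
\end{theorem}

Thus the joint Hurewicz map to all higher real $K$-theories has infinite kernel at every prime.

The closest earlier result is Hill's theorem that $\eta^3$ vanishes in every stage of the tower \cite{Hill}. That class is nevertheless visible, since $TMF$ detects it. Li--Shi--Wang--Xu found many classes detected at the bottom of the tower \cite{LSWX}. For an individual theory there are horizontal vanishing lines, made explicit at $p=2$ by Duan--Li--Shi \cite{DLS}, and Carrick has computed the chromatic defect \cite{defect}. These invariants grow without bound with the height and the group, so they do not control the union of the Hurewicz images. We obtain bounds that depend on neither.

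Let $e=e(h)$ be the largest integer such that $(p-1)p^{e-1}$ divides $h$, with $e=0$ if $p-1\nmid h$. For a finite $p$-group $G$, let $G(h)$ be the subgroup generated by the elements of order dividing $p^e$. Below, $M$ is a generalized Moore ring spectrum of type $h$, and $v\in\pi_*M$ is a power of $v_h$ (see Section \ref{sec:moore}).

\begin{theorem}\label{thm:transfer}
There is an integer $N$, depending only on $(M,v)$, with the following property. For every Lubin--Tate theory $E=E(k,\Gamma)$ and every finite $p$-subgroup $G\subset\Aut(\Gamma)$, the class $v^N\in\pi_*(E^{hG}\otimes M)$ is a transfer from $G(h)$.
\end{theorem}

Carrick and Hill \cite{CH} showed that, for $m>0$, the $MU$-homology of $\BPG^G$ contains classes of odd degree unless $G=C_2$ and $m\le2$. Our method shows that this failure of evenness is uniformly small.

\begin{theorem}\label{thm:MU}
Let $p=2$. There is an integer $N$, depending only on $(M,v)$, such that for every nontrivial cyclic $2$-group $G$ and every $\MUG$-module $X$, the class $v^N$ annihilates the kernel and cokernel of the restriction map
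\[
MU_*(X^G\otimes M)\to MU_*(X\otimes M)^G.
\]
In particular, $v^N$ annihilates the odd part of $MU_*(\BPG^G\otimes M)$ whenever $m|G|/2\ge h-1$.
\end{theorem}

The uniformity comes from algebraic $K$-theory. We show that the $C_p$-geometric fixed points of the connective cover of $E$ form an $\F_p$-algebra. The part of the theory that is not seen by homotopy orbits is therefore governed by the norms $N_e^{C_{p^n}}H\F_p$. As $n$ varies, these norms all occur in the topological restriction homology of one ring under $H\F_p$. That spectrum is telescopically acyclic by a theorem of Keenan--McCandless \cite{KM}, which rests on the purity theorem of Land--Mathew--Meier--Tamme \cite{LMMT}.

\begin{remark}
Our constants are not effective, and we do not determine the finite set of visible elements in the image of $J$. The hypothesis in Theorem \ref{thm:sphere}(2) cannot be dropped, since $KO$ detects the whole $\mu$-family. When $p-1$ divides $h$, Theorem \ref{thm:main} is a statement about $\pi_*V$, and we do not prove its analogue for the images of these families in $\pi_*\Sph$.
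\end{remark}

\subsection*{Summary}
Section \ref{sec:setup} sets up the theories and shows that $p$ is a transfer in them. Section \ref{sec:vanishing} proves a vanishing line that is uniform in the height and the group. Section \ref{sec:bounded} treats one group at all heights simultaneously, and Section \ref{sec:all} reduces to that case, proving Theorems \ref{thm:main} and \ref{thm:transfer}. Theorem \ref{thm:sphere} is proved in Section \ref{sec:sphere} and Theorem \ref{thm:MU} in Section \ref{sec:MU}.

Everything is $p$-local. We write $I_h=(p,v_1,\ldots,v_{h-1})$. The symbol $\tr$ denotes a transfer in homotopy, and $\Tr_K=\sum_{g\in K}g$ the algebraic trace.

\section{Theories, Moore rings and Euler classes}\label{sec:setup}

\subsection{The theories}
Let $MUP_\R$ denote periodic Real bordism.

\begin{definition}
A \emph{theory} is a pair $(E,G)$ of one of the following kinds.
\begin{enumerate}
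\item[(a)] $E=E(k,\Gamma)$ is a Lubin--Tate theory, and $G\subset\Aut(\Gamma)$ is a finite $p$-group.
\item[(b)] $p=2$, $E$ is the underlying ring of $N_{C_2}^{C_{2^n}}MUP_\R$, and $G\subset C_{2^n}$.
\end{enumerate}
\end{definition}

In both cases $E$ is an even $\mathbb{E}_\infty$-ring with a $G$-action and a unit in degree $2$, and each of $p,v_1,v_2,\ldots$ acts injectively on $\pi_*E$ modulo its predecessors. We regard $E$ as a cofree $G$-spectrum. It is then a $G$-commutative ring, so it has norms \cite[Theorem 2.4]{HM}. The group $G$ is cyclic or $Q_8$ \cite{Hew}. If $G$ is nontrivial, we write $Z=\langle\gamma\rangle$ for its unique subgroup of order $p$.

\begin{lemma}\label{lem:reduce}
Every visible class is detected by $E^{hG}$ for some theory $(E,G)$.
\end{lemma}

\begin{proof}
The spectrum $\MUG$ is cofree \cite{cofree} and is a unital retract of $N_{C_2}^GMUP_\R$. This deals with the tower.

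Let $G$ be a finite subgroup of the extended stabilizer group of $E(k,\Gamma)$. Put $G_0=G\cap\Aut(\Gamma)$, and let $G_1\subset G_0$ be a Sylow $p$-subgroup. For $y\in\pi_0E$, the image of $\tr_{G_1}^GN_e^{G_1}(y)$ in $k$ is
\[
[G_0:G_1]\cdot\Tr_{G/G_0}\big(\bar y^{|G_1|}\big).
\]
This is nonzero for some $y$, because $k$ is perfect. Hence some unit of $\pi_0E^{hG}$ is a transfer from $G_1$. By Frobenius reciprocity, restriction to $G_1$ is injective on $\pi_*(E^{hG}\otimes V)$.
\end{proof}

\begin{lemma}\label{lem:p}
Let $(E,G)$ be a theory with $G$ nontrivial. There is a coordinate $x\in E^0\CP^\infty$, with formal group law $F$, such that for every coefficient $c$ of
\[
\Theta(x)=x+_F\gamma x+_F\cdots+_F\gamma^{p-1}x\in\pi_0E[[x]]
\]
the norm $N_e^Z(c)\in\pi_0E^{hZ}$ is a transfer from the trivial group. Moreover, $p\in\pi_0E^{hZ}$ is a transfer from the trivial group.
\end{lemma}

\begin{proof}
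The norm induces a ring homomorphism $\overline N:\pi_0E\to\pi_0E^{hZ}/\tr$ with $\overline N(\gamma y)=\overline N(y)$. It therefore kills the ideal $J$ generated by the elements $\gamma y-y$. We show that $\Theta\equiv0$ modulo $J$.

In case (b) we may choose $x$ with $\gamma x=[-1](x)$, and then $\Theta=0$. In case (a) take any $x$. Over the complete local ring $S=\pi_0E/J$, the series $g=\gamma x$ is an automorphism of $F$ with $g^p=1$, and $\Theta=1+g+\cdots+g^{p-1}$ in $\mathrm{End}(F)$. So $\Theta\circ(g-1)=0$. The series $g-1$ is nonzero over the residue field, since $\gamma\ne1$ in $\Aut(\Gamma)$. By Weierstrass preparation, substitution of $g-1$ is injective on $S[[x]]$. Hence $\Theta=0$ over $S$.

Let $u\in\pi_2E$ be the unit obtained by restricting $x$ to $\CP^1$. The linear coefficient of $\Theta$ is $\sum_i\gamma^iu/u$. The norms of $u$ and $\gamma u$ differ by the action of $\gamma$ on the one-point compactification of $\mathbb C[Z]$. This action is equivariantly homotopic to the identity, because the group of equivariant unitary maps is connected. Thus $N_e^Z(\gamma^iu/u)=1$, and $p=\overline N(\sum_i\gamma^iu/u)=0$.
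\end{proof}

\subsection{Moore rings}\label{sec:moore}
Fix $h\ge1$. A \emph{Moore ring} is a generalized Moore spectrum
\[
M=\Sph/(p^j,v_1^{i_1},\ldots,v_{h-1}^{i_{h-1}})
\]
with a homotopy associative and commutative multiplication, together with a class $v\in\pi_*M$ that acts on $BP_*M$ as a positive power of $v_h$. Moore rings exist, and their exponents may be chosen successively as large as we like \cite{Dev,Bur}.

Let $V$ have type $h$, with a $v_h$-self map $v_V$. By \cite{HoS} we may choose $M$ so that the unit map $\iota:V\to M\otimes V$ is split injective, and there are $c,c'>0$ with
\begin{equation}\label{eq:selfmaps}
\iota\circ v_V^{c}=v^{c'}\cdot\iota .
\end{equation}
In Sections \ref{sec:vanishing}--\ref{sec:MU} we work with a Moore ring $(M,v)$ in which $p^j=0$. A \emph{constant} is an integer that depends only on $(M,v)$.

\subsection{Euler classes}
For $G$ a nontrivial cyclic $p$-group or $Q_8$, let $\lambda$ be a faithful irreducible complex representation. The group acts freely on the unit sphere $S(\lambda)$. Write $a:S^0\to S^\lambda$ for the Euler class.

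\begin{lemma}\label{lem:euler}
Let $G$ be cyclic, let $K\subset G$, and let $A$ be a homotopy commutative ring $G$-spectrum. If $y,w\in\pi_*^GA$ satisfy $a^ky=0$ and $\res_Kw=0$, then $yw^{2k}=0$.
\end{lemma}

\begin{proof}
Put $\lambda'=\lambda^{\otimes|K|}$. The sphere $S(k\lambda')$ has cells of type $G/K$ in the $2k$ dimensions $0,\ldots,2k-1$. So $w^{2k}$ vanishes on it and is divisible by $a_{\lambda'}^k$. The $|K|$-th power map $S^\lambda\to S^{\lambda'}$ shows that $a_{\lambda'}$ is a multiple of $a$.
\end{proof}

\section{A uniform vanishing line}\label{sec:vanishing}

Write $H=H\F_p$. Each spectrum $(N_e^QH)^Q$ is acyclic for the telescope $M[v^{-1}]$, because isotropy separation builds it in finitely many steps from homotopy orbits of $H$-modules. The point of the next result is that the exponent does not grow with $Q$.

We use the theorem of Keenan--McCandless \cite{KM} in the following form: if a connective $\mathbb{E}_1$-ring $R$ is $L_h^f$-acyclic, then $L_{T(h)}\TR(R)=0$. We apply it to the $p$-typical summand $\TR(R)=\lim_n\THH(R)^{C_{p^n}}$.

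\begin{proposition}\label{prop:TR}
There is a constant $N$ such that $v^N=0$ in $\pi_*((N_e^QH)^Q\otimes M)$ for every cyclic $p$-group $Q$.
\end{proposition}

\begin{proof}
For a ring $A$ and a bimodule $L$, the tensor algebra $T_A(L)$ has a natural weight decomposition
\[
\THH(T_A(L))\simeq\THH(A)\oplus\bigoplus_{i\ge1}S^1_+\otimes_{C_i}\THH(A;L^{\otimes_Ai}).
\]
The summands of positive weight form a cyclotomic spectrum $\widetilde{\THH}(T_A(L))$. Consider
\[
T=T_\Sph(H)\longrightarrow R=T_H(H\otimes H),
\]
induced by $1\otimes\eta:H\to H\otimes H$. The bimodule $(H\otimes H)^{\otimes_Hi}$ is the induced bimodule $H\otimes H^{\otimes(i-1)}\otimes H$. Its Hochschild homology is therefore $H^{\otimes i}$, and the map
\[
H^{\otimes i}=\THH(\Sph;H^{\otimes i})\to\THH(H;(H\otimes H)^{\otimes_Hi})
\]
is an equivalence. Hence $\widetilde{\THH}(T)\to\widetilde{\THH}(R)$ is an equivalence of cyclotomic spectra. It follows that
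\[
W=\lim_n\widetilde{\THH}(T)^{C_{p^n}}
\]
is a retract of $\TR(R)$. The ring $R$ is connective and is an $H$-module, so \cite{KM} gives $W\otimes M[v^{-1}]=0$.

Let $Q=C_{p^n}$. In the norm model of $\THH$ \cite{ABGHLM}, the summand of $\THH(T)$ of weight $p^n$ is the genuine $Q$-spectrum $S^1_+\otimes_QN_e^QH$. Let $t\in\pi_0T$ be the unit of $H$ placed in weight one. Its norm $t_n\in\pi_0\THH(T)^{Q}$ is the image of $1$ under
\begin{equation}\label{eq:torus}
N_e^QH\to S^1_+\otimes_QN_e^QH .
\end{equation}
The $t_n$ are compatible under the restriction maps, so they lift to a class in $\pi_0W$. This class is killed by some $v^N$ in $\pi_*(W\otimes M)$. Thus $v^Nt_n=0$ for all $n$.

Finally, as a $Q$-spectrum the target of \eqref{eq:torus} is the mapping torus of the action of a generator of $Q$. That generator acts as the identity on $\pi_*^Q(N_e^QH\otimes M)$. So \eqref{eq:torus} is injective on $\pi_*^Q(-\otimes M)$, and $v^N\cdot1=0$.
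\end{proof}

\begin{theorem}\label{thm:vanishing}
There are constants $N$ and $k$ such that
\[
a^kv^N=0\quad\text{in }\pi_\bigstar^G(E\otimes M)
\]
for every theory $(E,G)$ with $G$ nontrivial. When $p=2$, the same relation holds in $\pi_\bigstar^G(\MUG\otimes M)$ for every nontrivial cyclic $2$-group $G$.
\end{theorem}

\begin{proof}
Let $X_0$ be a connective commutative ring $Z$-spectrum such that the unit of $\Phi^ZX_0$ factors through $H$. We first prove the relation for $X=N_Z^GX_0$.

Put $Q=G/Z$. Every nontrivial subgroup of $G$ contains $Z$, so
\[
(S^{\infty\lambda}\otimes X)^G\simeq(\Phi^ZX)^Q\simeq(N_e^Q\Phi^ZX_0)^Q ,
\]
where the second equivalence is the relative norm diagonal \cite{MSZ}. The unit of this spectrum factors through $(N_e^QH)^Q$. Take $N$ as in Proposition \ref{prop:TR}, enlarged so as to cover the one further group $Q=Q_8/Z$. Then $v^N$ vanishes in $\pi_d^G(S^{\infty\lambda}\otimes X\otimes M)$, where $d=N|v|$.

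The quotient $S^{\infty\lambda}/S^{k\lambda}$ is built from free cells of dimension greater than $2k$, and $X\otimes M$ is connective. So if $2k>d$, the map
\[
\pi_d^G(S^{k\lambda}\otimes X\otimes M)\to\pi_d^G(S^{\infty\lambda}\otimes X\otimes M)
\]
is injective. Hence $a^kv^N=0$, with $k$ independent of $G$ and $X_0$.

Taking $X_0=MU_\R$, for which $\Phi^ZX_0=MO$, gives the last assertion. For a theory, let $X_0$ be the connective cover of the $Z$-spectrum $E$. Then $\pi_0\Phi^ZX_0=\pi_0E^{hZ}/\tr$, in which $p=0$ by Lemma \ref{lem:p}. By the Hopkins--Mahowald theorem, the $\mathbb{E}_\infty$-ring $\Phi^ZX_0$ receives a ring map from $H$ (see \cite{MNN}). The unital map $N_Z^GX_0\to N_Z^GE\to E$ now transports the relation to $E$.
\end{proof}

\section{One group at all heights}\label{sec:bounded}

Here we fix the group and let the theory vary. We pass to a product of theories and localize it at a point. The stabilizer of the point acts on a formal group of height $h$, and this produces a map from a higher real $K$-theory of height $h$. Stabilizers are used in a similar spirit in \cite{defect}.

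\begin{proposition}\label{prop:bounded}
Let $K$ be a fixed cyclic $p$-group or $Q_8$.
\begin{enumerate}
\item There is an $N$ such that, for every theory $(E,K)$, the class $v^N\in\pi_*(E^{hK}\otimes M)$ is a transfer from $K(h)$.
\item Let $V$ be finite, and suppose that $x\in\pi_*(M\otimes V)$ is not detected by $E_h^{hH}$ for any finite $p$-subgroup $H\subset\Aut(\Gamma_h)$. There is an $N$ such that $v^Nx$ is not detected by $E^{hK}$ for any theory $(E,K)$.
\end{enumerate}
\end{proposition}

In this section $K(h)$ is the subgroup defined in the introduction, except in the phrases ``$K(h)$-local'' and $L_{K(h)}$, where it is Morava $K$-theory.

\begin{proof}
A theory for the trivial group is the restriction of one for no larger group in general, so we note that the argument below covers it: the assertions about $a$ and $\gamma$ are then not needed.

If one of the claims fails, there is a sequence of theories $(E_i,K)$ such that it fails for $E_i$ with $N=i$. Put $\bE=\prod_iE_i$ and $\bP=\bE^{hK}$. Since $M$ and $V$ are finite, it is enough to prove that
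\begin{enumerate}
\item[$(1')$] the transfer $\pi_*(\bE^{hK(h)}\otimes M)[v^{-1}]\to\pi_*(\bP\otimes M)[v^{-1}]$ is surjective;
\item[$(2')$] $x$ vanishes in $\pi_*(\bP\otimes M\otimes V)[v^{-1}]$.
\end{enumerate}
The ring $\bE$ is even and has a unit $u$ in degree $2$, and the $v_i$ act injectively modulo their predecessors. By Theorem \ref{thm:vanishing}, $a^k=0$ in $\bE\otimes M[v^{-1}]$. For any $\bE$-module $K$-spectrum $Y$, the spectrum $Y\otimes M[v^{-1}]$ is therefore a retract of its tensor product with $S(k\lambda)_+$. In particular it is cofree.

\emph{Step 1: localization.} The groups in $(1')$ and $(2')$ are modules over $R_0=\pi_0\bP$. The class $b=N_e^K(v_hu^{1-p^h})\in R_0$ acts invertibly on the underlying spectrum of $\bE\otimes M[v^{-1}]$, and hence on these modules. So we may check $(1')$ and $(2')$ after tensoring with the strict henselization $R$ of $R_0$ at a prime not containing $b$.

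Let $\bP\to\bP'$ be the ind-\'etale extension realizing $R_0\to R$ \cite[Theorem 7.5.0.6]{HA}. Form the $K$-spectrum $\bE'=\bP'\otimes_{\bP}\bE$, and let $A$ be the $K(h)$-localization of its underlying ring. The class $v_h$ is a unit in $\pi_*\bE'$, and $\pi_*A$ is the $I_h$-adic completion of $R\otimes_{R_0}\pi_*\bE$. The underlying spectrum of $\bE'\otimes M[v^{-1}]$ is $A\otimes M$. Fixed points commute with colimits, so cofreeness gives
\begin{equation}\label{eq:local}
R\otimes_{R_0}\pi_*(\bE^{hL}\otimes M\otimes V)[v^{-1}]\cong\pi_*(A^{hL}\otimes M\otimes V)
\end{equation}
for all $L\subset K$, compatibly with units and transfers. We may assume $A\neq0$.

\emph{Step 2: the local factors.} Put $\overline{A}=\pi_0\bE/I_h$ and $C=R\otimes_{R_0}\overline A=\pi_0A/I_h$. If $y\in\overline A^K$, then $y^{|K|}$ is the image of the norm of a lift of $y$. By flatness $C^K=R\otimes_{R_0}\overline A^K$. Since $C$ has characteristic $p$, every element of $C^K$ has its $|K|$-th power in the image of $R$. Thus $C^K$ is a strictly henselian local ring.

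The ring $C$ is integral over $C^K$, and $K$ permutes its maximal ideals transitively. So $C$ is a finite product of strictly henselian local rings. Choose one factor $C_1$, with residue field $\kappa$ and stabilizer $L\subset K$. The field $\kappa$ is algebraic over the separably closed residue field of $C^K$, so $L$ acts trivially on $\kappa$. Idempotents lift to the complete ring $\pi_0A$. Hence $A$ is coinduced from a factor $A_1$ with $L$-action, where $\pi_0A_1/I_h=C_1$, and $A^{hK}\simeq A_1^{hL}$.

\emph{Step 3: a map from $E_h$.} The ring $A_1$ is $K(h)$-local and even periodic. By \cite[Theorem 5.0.2]{EllII}, the space of $\mathbb{E}_\infty$-maps $E_h\to A_1$ is discrete. Its points are the pairs consisting of a homomorphism $f:\overline\F_p\to C_1$ and an isomorphism between $f^*\Gamma_h$ and the formal group of $A_1$ over $C_1$.

Fix one $f$. It is $L$-invariant, since it is determined by its reduction to $\kappa$. By Lazard's theorem the isomorphisms over $f$ are the sections of a limit of finite \'etale covers. As $C_1$ is strictly henselian, they form a nonempty torsor under $\Aut(\Gamma_h)$. Choose a point $\phi$ of this torsor. There is then a homomorphism $\rho:L\to\Aut(\Gamma_h)$ with $g\phi=\phi\rho(g)$. Since the mapping space is discrete, $\phi$ is $L$-equivariant. We obtain a ring map
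\[
E_h^{h\rho(L)}\to A_1^{hL}\simeq A^{hK}.
\]
By \eqref{eq:local}, this proves $(2')$.

\emph{Step 4: the stabilizer acts faithfully.} Suppose that $\rho$ is not injective. Then its kernel contains $Z=\langle\gamma\rangle$. Take the product of the coordinates given by Lemma \ref{lem:p}, and call it $z$. For each coefficient $c$ of $\Theta(z)$, the product $\prod_i\gamma^ic$ lies in $\Tr_Z(\pi_0\bE)$. The map $\pi_0\bE\to\kappa$ is $\gamma$-invariant, so $c^p=0$ in $\kappa$. Thus $\Theta=0$ over $\kappa$.

On the other hand, $\gamma$ fixes the coordinate obtained from $E_h$ by $\phi$, and it acts trivially on $\kappa$. So $\gamma z=z$ over $\kappa$, and $\Theta(z)=[p](z)$ there. This is nonzero, as the height is $h$, and we have a contradiction.

Hence $L$ embeds in $\Aut(\Gamma_h)$. An element of order $p^r>1$ in this group generates a subfield of degree $(p-1)p^{r-1}$ in a division algebra of degree $h$ over $\mathbb Q_p$. That degree must divide $h$, so $L\subset K(h)$. The unit of $A^{hK}$ is the transfer from $L$ of the idempotent defining $A_1$, so it is a transfer from $K(h)$. This proves $(1')$.
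\end{proof}

\section{All groups at once}\label{sec:all}

To pass to large cyclic groups we need an elementary lemma, which is a multiplicative relative of the Tate orbit lemma of \cite{NS}.

\begin{lemma}\label{lem:trace}
Let a nontrivial cyclic $p$-group $Q$ act on a graded commutative ring $A$ with $p^jA=0$. Let $z\in A^Q$ have even degree, and suppose that $z\in\Tr_{C_p}(A)$. Then $z^{2j}\in\Tr_Q(A)$.
\end{lemma}

\begin{proof}
First work modulo $p$. Let $g$ generate $Q$, and put $\delta=g-1$, $n=|Q|$ and $s=n-n/p$. Then $\Tr_Q=\delta^{n-1}$ and $\Tr_{C_p}=\delta^s$. Write $z=\delta^sy$, so that $\delta^{s+1}y=0$. Define
\[
\F_p[X,Y]/(X^{s+1},Y^{s+1})\to A/p,\qquad X^rY^{r'}\mapsto\delta^ry\cdot\delta^{r'}y .
\]
This map intertwines multiplication by $X+Y+XY$ with $\delta$. Since $2s\ge n$, there are $r,r'\le s$ with $r+r'=n-1$. We have
\[
(X+Y+XY)^{n-1}X^{s-r}Y^{s-r'}=\binom{n-1}{r}X^sY^s ,
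\]
and the binomial coefficient is $\pm1$ modulo $p$. So $z^2$ is a $Q$-trace modulo $p$.

It follows that $z^2$ annihilates $\widehat H^0(Q;p^iA/p^{i+1}A)$ for each $i$. By the exact sequences in Tate cohomology, $z^{2j}$ annihilates $\widehat H^0(Q;A)=A^Q/\Tr_Q(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
We prove the statement for all theories, including those of kind (b). Transfers form an ideal, so we are free to increase $N$. Proposition \ref{prop:bounded}(1) gives a constant $N_1$ that works for $Q_8$ and for all cyclic groups of order at most $p^{e+1}$.

Let $G$ be a larger cyclic group. Put $K=G(h)$, and let $K'$ be the subgroup of order $p|K|$, so that $K'(h)=K$. The group $G/K$ acts on $A=\pi_*(E^{hK}\otimes M)$. The invariant class $v^{N_1}$ is a transfer from $K$ to $K'$, so in $A$ it lies in the image of $\Tr_{K'/K}$. By Lemma \ref{lem:trace} there is a $y\in A$ with $v^{2jN_1}=\Tr_{G/K}(y)$. The class
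\[
w=v^{2jN_1}-\tr_K^G(y)\in\pi_*(E^{hG}\otimes M)
\]
therefore restricts to zero on $K$. Let $N$ and $k$ be as in Theorem \ref{thm:vanishing}. Lemma \ref{lem:euler} gives $v^Nw^{2k}=0$. Expanding this equation shows that $v^{N+4jkN_1}$ is a transfer from $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A $v_h$-self map acts invertibly on $E_h^{hH}\otimes V$. So if $E_h^{hH}$ detects $x$, it detects every member of the family.

Conversely, suppose that no $E_h^{hH}$ detects $x$. Choose a Moore ring $(M,v)$ with $\iota:V\to M\otimes V$ split injective. By \eqref{eq:selfmaps} and Lemma \ref{lem:reduce}, it suffices to find one power of $v$ that annihilates $\iota x$ in $\pi_*(E^{hG}\otimes M\otimes V)$ for all theories.

Only finitely many groups occur as $G(h)$. By Proposition \ref{prop:bounded}(2) there is an $N'$, independent of the theory, such that $v^{N'}\iota x$ restricts to zero on $G(h)$. Write $v^N=\tr_{G(h)}^G(y)$ as in Theorem \ref{thm:transfer}. Then
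\[
v^{N+N'}\iota x=\tr_{G(h)}^G\big(y\cdot\res(v^{N'}\iota x)\big)=0.\qedhere
\]
\end{proof}

\section{Families in the sphere}\label{sec:sphere}

To get from $V$ to the sphere, we lift a power of $v$ to an integral class that annihilates torsion.

\begin{proposition}\label{prop:B}
Suppose that $p-1\nmid h$, or that $p=2$, $h=1$ and $8$ divides $|v|$. There is a constant $N$ such that every theory has a class $B\in\pi_*E^{hG}$ with the following properties.
\begin{enumerate}
\item The image of $B$ in $\pi_*(E^{hG}\otimes M)$ is $v^N$.
\item $B$ annihilates the torsion in $\pi_dE^{hG}$, for all $d$ in the first case, and for $d\not\equiv1,2\pmod8$ in the second.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $v^{N_1}=\tr_{G(h)}^G(y)$ by Theorem \ref{thm:transfer}. If $G(h)$ is trivial, then $y$ lifts to some $\tilde y\in\pi_*E$. The class $B=\tr(\tilde y)$ annihilates all torsion, because $\pi_*E$ is torsion free. We may replace $B$ by $\tr(\tilde y')$, with $\tilde y'$ a lift of $v^iy$, to increase the exponent.

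Otherwise $p=2$, $h=1$, $M=\Sph/2^j$ and $G(h)=Z=C_2$. The $C_2$-spectrum $E$ is Real oriented, by \cite{HS} in case (a). Recall from \cite{HK} that $a_\sigma^3\overline v_1=0$ in $\pi_\bigstar BP_\R$, and that there is a class
\[
b=\overline v_1^3\cdot[\overline v_1u_{2\sigma}^2]\in\pi_8^{C_2}BP_\R
\]
restricting to $v_1^4$. Thus $b$ annihilates every class of filtration at least $3$ in the homotopy fixed point spectral sequence of $E^{hZ}$, since such a class is divisible by $a_\sigma^3$.

On the $E_2$-page, filtration $0$ is torsion free, and filtrations $1$ and $2$ lie in stems congruent to $1$ and $2$ modulo $4$. In stems $5$ and $6$ modulo $8$, the differential $d_3(u_{2\sigma})=a_\sigma^3\overline v_1$ is injective on these two lines, because $v_1$ acts injectively on $\pi_*E/2$. Therefore
\begin{equation}\label{eq:b}
b\text{ annihilates the torsion in }\pi_dE^{hZ}\text{ for }d\not\equiv1,2\pmod 8.
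\end{equation}

Let $|v|=8i$. The class $v^2-b^{2i}\in\pi_*(E^{hZ}\otimes M)$ restricts to zero on the trivial group. By Theorem \ref{thm:vanishing} and Lemma \ref{lem:euler}, there is a constant $N_2$ with $v^{N_2}=b^2c$ for some $c$. The degree of $cy$ is divisible by $8$. By \eqref{eq:b}, $b$ kills its image under the boundary map of $\Sph/2^j$. So $bcy$ is the reduction of a class $w\in\pi_*E^{hZ}$. Put $B=\tr_Z^G(bw)$. It reduces to $\tr_Z^G(b^2cy)=v^{N_1+N_2}$, and (2) follows from \eqref{eq:b} and Frobenius reciprocity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}(2)]
Write $v_V$ for the self map, and choose $M$ so that $\iota:V\to M\otimes V$ has a retraction $r$. Let $f\in\pi_*V$ and $g:V\to\Sph^0$. By \eqref{eq:selfmaps} there is a $t_0$, independent of $f$, such that for $t\ge t_0$ we have $\iota v_V^tf=v^Ny$ with $y\in\pi_*(M\otimes V)$. In $\pi_*E^{hG}$ this gives
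\[
gv_V^tf=gr(v^Ny)=B\cdot gr(y).
\]
The class $gr(y)$ is torsion, so the product is zero. Lemma \ref{lem:reduce} completes the proof. The families $\beta_t$ and $\gamma_t$ are of this form, with $V=V(1)$ and $V=V(2)$.
\end{proof}

The image of $J$ contains elements of unbounded order, so no single Moore spectrum accounts for it. We use Adams vanishing lines to control the dependence on the order.

Put $q=2p-2$, and let $\cdots\to F_1\to F_0=\Sph$ be the canonical mod $p$ Adams tower. Let $\mu=1/5$ if $p=2$, and $\mu=1/(p^2-p-1)$ otherwise. In both cases $\mu<1/q$. We say that a spectrum $Y$ \emph{satisfies} $(r,c)$ if
\[
\pi_d(F_{s+r}\otimes Y)\to\pi_d(F_s\otimes Y)
\]
is zero whenever $s\ge\mu d+c$. This condition passes to retracts. An extension of spectra satisfying $(r,c)$ and $(r',c)$ satisfies $(r+r',c)$.

\begin{lemma}[cf.\ \cite{HPS}]\label{lem:line}
For each finite complex $F$ of type at least $2$, there are $r$ and $c$ such that $Y\otimes F$ satisfies $(r,c)$ for every connective $Y$.
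\end{lemma}

\begin{proof}
The complexes $F$ with this property form a thick subcategory. So it suffices to treat $F=V(1)$ for $p$ odd, and a complex with cohomology $\mathcal A(1)$ for $p=2$. By passing to filtered colimits we may take $Y$ to be finite. The Adams $E_2$-page of $Y\otimes F$ then has a vanishing line of slope $\mu$, whose intercept is independent of $Y$ \cite{AD,MW}. This gives the claim with $r=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}(1)]
When $p=2$, the image of $J$ in degrees $8i$ and $8i+1$ consists of multiples of classes in the image of $J$ in degree $8i-1$. So for every $p$ we need only consider an element $\alpha$ of degree $d\equiv3\pmod 4$. Such an element has Adams filtration at least $d/q-O(\log d)$ \cite{DM,Th}. Lift it to $\tilde\alpha\in\pi_dF_s$ with $s=d/q-O(\log d)$.

In positive stems, $\Ext_{\mathcal A}(\F_p,\F_p)$ has a vanishing line of slope $1/q$. Hence the finite group $\pi_dF_s$ is killed by $p^l$ for some $l=O(\log d)$.

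Take $h=1$ and $M=\Sph/p^j$, with $8$ dividing $|v|$, and let $N$ be as in Proposition \ref{prop:B}. Let $(E,G)$ be any theory. Put $P=\tau_{\ge0}E^{hG}$, and let $Y=P/B$. For degree reasons, the equation $B=v^N$ already holds in $\pi_*(P\otimes M)$. Since $B^2$ acts as zero on $Y$, the class $v^{2N}$ acts as zero on $Y\otimes M$. So $Y\otimes M$ is a retract of $Y\otimes M/v^{2N}$. By Lemma \ref{lem:line}, it satisfies $(r,c)$ for constants $r$ and $c$. It follows that $Y\otimes\Sph/p^{jl}$ satisfies $(lr,c)$.

The class $\tilde\alpha$ is the boundary of a class in $\pi_{d+1}(F_s\otimes\Sph/p^{jl})$. Let $\hat\alpha$ be the image of the latter in $\pi_{d+1}(P\otimes\Sph/p^{jl})$. Since $\mu<1/q$, we have
\[
s-lr\ge\mu(d+1)+c
\]
for all $d$ beyond a bound that does not depend on the theory. For such $d$, the class $\hat\alpha$ vanishes in $Y\otimes\Sph/p^{jl}$, and so $\hat\alpha=Bz$ for some $z$. Applying the boundary map gives $\alpha=B\cdot\partial z$ in $\pi_dP$. The class $\partial z$ is torsion, and its degree is congruent to $d$ modulo $8$. By Proposition \ref{prop:B}, $\alpha$ vanishes in $\pi_dE^{hG}$.
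\end{proof}

\section{The $MU$-homology of the connective models}\label{sec:MU}

We finish with the connective models at $p=2$, where $MU$ carries the trivial action.

\begin{proof}[Proof of Theorem \ref{thm:MU}]
Consider first the underlying homotopy ring $A_0$ of $MU\otimes MU_\R\otimes M$, with its action of $C_2=\langle\gamma\rangle$. Let $J\subset A_0$ be the ideal generated by the elements $\gamma y-y$.

The two complex orientations are related by $x_R=f(x_L)$ for some $f\in A_0[[x]]$. We have $\gamma x_L=x_L$ and $\gamma x_R=-[-1](x_R)$. Since $\gamma f\equiv f$ modulo $J$, it follows that $[-1](x)\equiv x$ modulo $(2)+J$. So the $2$-series vanishes modulo this ideal, and $v\in(2)+J$. Hence $v^j\in J$.

The map $y\mapsto y\cdot\gamma y$ is a ring homomorphism modulo traces, and it kills $J$. Therefore $v^{2j}\in\Tr_{C_2}(A_0)$.

Now let $A$ be the underlying homotopy ring of $\mathcal R=MU\otimes\MUG\otimes M$. It receives a $C_2$-equivariant ring map from $A_0$. By Lemma \ref{lem:trace}, $v^{4j^2}=\Tr_G(y)$ for some $y\in A$. The class $v^{4j^2}-\tr_e^G(y)\in\pi_*^G\mathcal R$ restricts to zero on the trivial group. By Theorem \ref{thm:vanishing} and Lemma \ref{lem:euler}, there is a constant $N$ with $v^N=\tr_e^G(y')$ for some $y'\in A$.

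For an $\MUG$-module $X$, the spectrum $MU\otimes X\otimes M$ is a homotopy $\mathcal R$-module with fixed points $MU\otimes X^G\otimes M$. If $x$ restricts to zero, then $v^Nx=\tr(y'\res x)=0$. If $x'$ is an invariant underlying class, then $v^Nx'=\res\tr(y'x')$. This proves the first statement.

For $n=m|G|/2$, the sequence $(2,v_1,\ldots,v_n)$ is regular on the underlying homotopy of $\BPG$ \cite[Section 3]{CH2}. So for $n\ge h-1$, the underlying $MU$-homology of $\BPG\otimes M$ is even. The odd classes then lie in the kernel of restriction.
\end{proof}

\end{document}
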